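\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]

\begin{document}

\title[Unit density without rectifiability in a Carnot group]
{A purely unrectifiable set with unit Hausdorff density in a Carnot group of step two}
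\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact purely unrectifiable subset of a product of Heisenberg groups whose Hausdorff measure has density one at every point. The ambient distance is homogeneous and geodesic, so the Besicovitch--Marstrand--Mattila theorem does not extend to all homogeneous distances. The proof combines an upper blow-up with the construction of a disconnected periodic space whose balls are isodiametric and have exactly Euclidean volume growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic theme of Geometric Measure Theory is to recover the regularity of a set from the measure of its small balls. Homogeneous groups are a natural test for such results. They are finite dimensional and have translations and dilations, but their distances need not come from a vector space norm.

Let $\cH^n$ be the Hausdorff measure with gauge $(\diam A)^n$. A subset $\Sigma$ of a metric space, with $\cH^n(\Sigma)<\infty$, has \emph{unit density} if
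\begin{equation}\label{eq:density}
\lim_{r\to0}\frac{\cH^n(\Sigma\cap\B(x,r))}{(2r)^n}=1
\end{equation}
for $\cH^n$-almost every $x\in\Sigma$. Rectifiable sets have unit density in every metric space, \cite{Kir}. In Euclidean space the converse is the theorem of Besicovitch, Marstrand and Mattila, \cite{Bes}, \cite{Mar}, \cite{Mat}. For $n=1$ the converse holds in every metric space, \cite{PT}, and for a long time the same was conjectured for all $n$.

Two works are closest to ours. Julia and Merlo proved that every homogeneous group carries \emph{some} homogeneous distance for which unit density implies rectifiability, \cite[Theorem~1.2]{JM}. Their argument uses the shape of the unit ball, and it leaves open whether the conclusion holds for every homogeneous distance. Bate then disproved the conjecture for general metric spaces, constructing a purely $2$-unrectifiable space in which all balls have measure $(2r)^2$, \cite{Bate}. This does not decide the question in homogeneous groups: condition \eqref{eq:density} is not bi-Lipschitz invariant, so it is lost under the usual embeddings.

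We answer the question in the negative. Here $\H^1$ is the first Heisenberg group, and $\cS^n$ and $\cC^n$ are the spherical and the centered Hausdorff measure.

\begin{teo}\label{t:main}
For every sufficiently large integer $n$ there exist a finite direct product $\G=\H^1\times\cdots\times\H^1$, a geodesic homogeneous distance on $\G$ and a compact set $\Sigma\subset\G$, with $0<\cH^n(\Sigma)<\infty$, such that
\begin{enumerate}
\item the limit \eqref{eq:density} holds at every $x\in\Sigma$, uniformly in $x$;
\item the measures $\cH^n$, $\cS^n$ and $\cC^n$ coincide on $\Sigma$;
\item $\Sigma$ is purely $n$-unrectifiable.
\end{enumerate}
\end{teo}

Together with \cite{JM}, this shows that in one and the same group the characterization of rectifiability by unit density holds for one homogeneous distance and fails for another.

Our computation of the Hausdorff measure resembles the scheme of Corni and Magnani, \cite{CM}. They start from an explicit measure, find its Federer density by solving an extremal problem in the blow-up, and apply the measure-theoretic area formula of \cite{Mag}. When the centered ball solves the extremal problem, the Federer density equals the centered density, and this gives their equality between $\cS^n$ and $\cC^n$. For $\cH^n$ the competitors are all sets of a given diameter, so we need blow-ups whose balls are isodiametric.

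Our blow-ups are \emph{models}, namely finite products of lines, lattices, circles and two-point spaces (Definition~\ref{d:model}). A model looks like a normed space at very large scales and at very small scales, and it is \emph{closed} when these two normed spaces agree. The main technical result is the following.

\begin{teo}\label{t:model}
There exists a closed isodiametric model, having a two-point factor, in which every ball of radius $r>0$ has measure $cr^n$, for some $c>0$ and some integer $n$.
\end{teo}

Since the model is closed, it can be inserted into itself along a lacunary sequence of scales. The resulting space is flat between these scales and disconnected at each of them. Only boundedly many factors are active at any scale, which is why a finite dimensional group can contain it. Noncommutativity is used only to embed a circle isometrically (Lemma~\ref{l:circle}).

The proof of Theorem~\ref{t:model} has three steps. First, we show that a three dimensional lattice can hide small compact factors without destroying the isodiametric property (Proposition~\ref{p:screen}). This produces many closed models. Second, a duality argument shows that the errors in their volume growth can be made to cancel approximately in a product (Proposition~\ref{p:cone}). Third, the remaining error is removed by deforming one convex body (Proposition~\ref{p:flex}).

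The duality argument gives no explicit value of $n$. Our distance is designed for the purpose, and we make no claim about sub-Riemannian distances or finite dimensional normed spaces.

\section{Definitions and preliminary results}

Balls are closed. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Circles in products of Heisenberg groups}

The group $\H^1$ is $\R^3$ with the product
\[
(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'+\tfrac12(xy'-x'y)\big)
\]
and the dilations $(x,y,z)\mapsto(\lambda x,\lambda y,\lambda^2z)$. A distance is \emph{homogeneous} if it is left invariant and $1$-homogeneous under dilations. We equip $\H^1$ with the geodesic homogeneous distance in which a horizontal curve has length $\int|\dot x|+|\dot y|$. On $(\H^1)^4$ we take the maximum $d_*$ of the four distances.

\begin{lem}\label{l:circle}
Every circle, with its length distance, embeds isometrically in $((\H^1)^4,d_*)$.
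\end{lem}

\begin{proof}
A closed planar curve with $\int|\dot x|=a$ and $\int|\dot y|=b$ encloses a signed area of at most $ab/4\le(a+b)^2/16$. Hence $(0,0,1)$ has distance $4$ from the origin. Let $\gamma$ be the unit speed horizontal lift of the polygon with vertices
\[
(0,0),\,(1,0),\,(1,1),\,(0,1),\,(0,0),\,(1,0),\,(1,-1),\,(0,-1),\,(0,0).
\]
The two squares have opposite areas, so $\gamma$ is a $1$-Lipschitz map on $\R/8\Z$. For $s\in[0,1]$ we have $\gamma(s+4)=\gamma(s)(0,0,1)$. Thus $s\mapsto(\gamma(s-l))_{l=0}^3$ is $1$-Lipschitz and preserves the distance of every antipodal pair. By the triangle inequality it preserves all distances. Other lengths are obtained by dilation.
\end{proof}

\subsection{Measures and area formula}

The measures $\cS^n$ and $\cC^n$ are built with the gauge $(2r)^n$, from arbitrary balls and from balls centered in the set, respectively; see \cite[Section~2]{JM}. One has $\cH^n\le\cS^n\le\cC^n$. We need only the following case of the measure-theoretic area formula.

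\begin{prop}\label{p:area}
Let $\mu$ be a finite Borel measure on a compact subset $\Sigma$ of a metric space. Assume that, as $r\to0$,
\begin{equation}\label{eq:federer}
\mu(\B(x,r))\ge(1-o(1))(2r)^n\quad\text{and}\quad\mu(A)\le(1+o(1))(2r)^n,
\end{equation}
uniformly over $x\in\Sigma$ and over compact $A\subset\Sigma$ with $\diam A\le2r$. Then $\mu=\cH^n=\cS^n=\cC^n$ on the Borel subsets of $\Sigma$.
\end{prop}

\begin{proof}
The second inequality gives $\mu\le\cH^n$. The measure $\mu$ is Ahlfors regular, so $\mu$-null sets are $\cC^n$-null and Vitali's covering theorem holds, \cite[Chapter~1]{Hei}. We cover almost all of a given set by small disjoint balls, centered in the set and contained in a given neighborhood of it. The first inequality then gives $\cC^n\le\mu$.
\end{proof}

A set $\Sigma$ is \emph{purely $n$-unrectifiable} if $\cH^n(f(A))=0$ for every Lipschitz map $f:A\to\Sigma$ with $A\subset\R^n$. By \cite[Lemma~4 and Theorem~7]{Kir}, a compact set that is not purely $n$-unrectifiable contains a bi-Lipschitz image of a compact subset of $\R^n$ of positive measure.

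\subsection{Models}

A norm on $\R^I$ is \emph{absolute} if it depends only on the absolute values of the coordinates. It is then nondecreasing in each of them.

\begin{deff}\label{d:model}
A \emph{model} is a finite product $X=\prod_{i\in I}X_i$ in which each factor is a \emph{line} $\R$, a \emph{lattice} $\lambda_i\Z$, a \emph{circle} $\R/2\lambda_i\Z$ or a \emph{digit} $\lambda_i\Z/2\lambda_i\Z$. It carries a Haar measure $\mu$ and a distance
\[
d(x,y)=\cN\big((|x_i-y_i|)_{i\in I}\big),
\]
where $\cN$ is an absolute norm and $|\cdot|$ is the distance from zero. We put $V_X(r)=\mu(\B(0,r))$. The model is \emph{isodiametric} if $\mu(A)\le V_X(r)$ for every $r>0$ and every compact $A$ with $\diam A\le2r$.

The normed space $X_\infty$ is the restriction of $\cN$ to the line and lattice coordinates, and $X_0$ is its restriction to the line and circle coordinates. The model is \emph{closed} if a bijection of the coordinates induces an isometry from $X_0$ to $X_\infty$.
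\end{deff}

Compact factors always carry probability measures. We denote by $X\oplus_1Y$ and $X\oplus_\infty Y$ the product with the sum and with the maximum of the distances. The model $\lambda X$ is obtained by multiplying all the $\lambda_i$ by $\lambda$. This preserves $X_0$, $X_\infty$ and the isodiametric property.

If $n=\dim X_\infty$, then $V_X(r)/r^n$ tends to some $c_X>0$ as $r\to\infty$. We define the \emph{defect} of $X$ by
\[
\phi_X(t)=\log\big(t^nV_X(1/t)/c_X\big),\qquad\phi_X(0)=0 .
\]
It satisfies
\[
\phi_{X\oplus_\infty Y}=\phi_X+\phi_Y,\qquad\phi_{\lambda X}(t)=\phi_X(\lambda t).
\]
For large $t$ it equals $(\dim X_\infty-\dim X_0)\log t$ plus a constant. In particular, the defect of a closed model is eventually equal to a constant $\phi_X(\infty)$. We will also use the formula
\begin{equation}\label{eq:integral}
V_{\ell_1^K\oplus_1Y}(r)=c\int_0^r(r-\varrho)^{K-1}V_Y(\varrho)\,d\varrho .
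\end{equation}

\subsection{A rearrangement inequality}

We call \emph{elementary} the following models: $\Z^m$ with the $\ell_1$ distance, the $\oplus_1$ sum $\T^m$ of $m$ circles of diameter one, and the $\oplus_1$ sum $Q_{M,\delta}$ of $M$ digits of diameter $\delta/M$. We write $\T=\T^1$.

A function $u:Y\to[0,\infty]$ is \emph{admissible} if $u(y)+u(z)\ge d(y,z)$ for all $y,z\in Y$. If $u\not\equiv\infty$, then $y\mapsto\inf_z(u(z)+d(y,z))$ is an admissible $1$-Lipschitz minorant of $u$. Passing to this minorant settles all questions of measurability below.

We give the integers $0,1,-1,2,-2,\dots$ the \emph{ranks} $0,1,2,3,4,\dots$. A \emph{down-set} is a subset of $\Z^m$ that is stable under lowering the rank of a coordinate. Two points $i,j\in\Z^m$ are \emph{opposite} if $i_lj_l\le0$ for all $l$, in which case $|i-j|=|i|+|j|$. For subsets of $\{0,1\}^m$ the next lemma is Berge's theorem, \cite{Ber}; see also \cite{EHS}.

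\begin{lem}\label{l:match}
Let $D\subset\Z^m$ be a finite down-set. Put $D^*=D$ if $\#D$ is even and $D^*=D\setminus\{0\}$ otherwise. Then $D^*$ can be partitioned into pairs of opposite points.
\end{lem}

\begin{proof}
We use induction, the case $m=0$ being trivial. Apply the statement to each layer $\{x\in\Z^{m-1}:(x,h)\in D\}$, and regard all the resulting pairs as edges of one multigraph on $\Z^{m-1}$. Group the unmatched origins of the odd layers two by two into loops. The degree of $x$ is then the cardinality of $H_x=\{h:(x,h)\in D^*\}$.

Orient the edges so that at each vertex the outdegree and the indegree differ by at most one. After reversing all edges if necessary, the outdegree at the origin is at least the indegree. Each $H_x$ is an initial segment for the rank, except that $0$ may have been removed from $H_0$. Hence we can distribute the elements of $H_x$ among the ends of edges at $x$, with nonnegative numbers on outgoing ends and nonpositive numbers on incoming ends. Each edge now gives a pair of opposite points.
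\end{proof}

The next proof uses two-point rearrangements, as in Kleitman's diameter theorem, \cite{Kle}.

\begin{lem}\label{l:major}
Let $Y$ be elementary or isodiametric, and let $u$ be admissible on $Y$. If $F:[0,\infty]\to[0,\infty)$ is continuous, convex and eventually zero, then
\begin{equation}\label{eq:major}
\int_YF(u)\,d\mu\le\int_YF(|y|)\,d\mu(y).
\end{equation}
For $Y=\Z^m$ and $\varrho>0$ one has, more precisely,
\begin{equation}\label{eq:stable}
\sum_j(\varrho-u(j))_+\le\sum_j(\varrho-|j|)_+-\min\{\min u,\,\dist(\varrho,\Z)\}.
\end{equation}
\end{lem}

\begin{proof}
The set $\{u\le\varrho\}$ has diameter at most $2\varrho$, which proves the isodiametric case. In the other cases it suffices to take $F=(\varrho-\cdot)_+$.

Let $Y=\Z^m$, and redefine $u=\infty$ outside the finite set $D=\{u<\varrho\}$. Consider a reflection $j_l\mapsto-j_l$ or $j_l\mapsto1-j_l$. On each pair of mirror points, move the smaller value of $u$ to the point of lower rank. The points of lower rank all lie on one side of the mirror, and reflecting one of two points on that side does not decrease their distance. Therefore the new function is admissible. Each nontrivial step decreases the sum of the ranks weighted by $(\varrho-u)_+$, and only finitely many configurations can occur. So we may assume that $u$ is nondecreasing in each rank. Lemma~\ref{l:match} now gives
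\[
\sum_D(\varrho-u(j))\le\sum_D(\varrho-|j|),
\]
and $\min u$ may be subtracted on the right when $\#D$ is odd. If $D=\{|j|<\varrho\}$, then $\#D$ is odd. Otherwise the right-hand side is at most $\sum_j(\varrho-|j|)_+-\dist(\varrho,\Z)$. This proves \eqref{eq:stable}. If $D\subset\{0,1\}^m$, this inclusion is preserved at each step, and we obtain \eqref{eq:major} for $Q_{M,\delta}$.

The same rearrangement works in $(\Z/2^b\Z)^m$, with ranks $0,\dots,2^b-1$. Writing the ranks in binary turns $D$ into a down-set of $\{0,1\}^{bm}$. Thus $D^*$ splits into pairs $y,z$ whose ranks satisfy $p_l+p_l'<2^b$ for all $l$. The points with coordinates $\lfloor p_l/2\rfloor$ and $-\lfloor p'_l/2\rfloor$ have ranks at most those of $y$ and $z$, and their distance is at least $|y|+|z|-2m$. Hence
\[
\sum(\varrho-u(y))_+\le\sum(\varrho+m-|y|)_+.
\]
For $\T^m$ we take $u$ Lipschitz, apply this inequality on finer and finer grids, and pass to the limit.
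\end{proof}

\section{Isodiametric models}

We begin with three direct constructions. In their proofs $A$ is a compact set with $\diam A\le2r$, and the admissible functions associated with $A$ are set equal to $\infty$ on empty fibers.

\begin{lem}\label{l:sums}
If $X$ and $Y$ are isodiametric, so is $X\oplus_\infty Y$. If $Y$ is elementary or isodiametric and $E$ is $\R^k$, $k\ge1$, with an absolute norm, then $E\oplus_1Y$ is isodiametric. In particular, so is $E$.
\end{lem}

\begin{proof}
For the first claim, $A$ lies in the product of its projections. For the second, give measure one to the unit ball of $E$, and let $R(y)^k$ be the measure of the fiber $A_y\subset E$. The set $A_y-A_z$ lies in the ball of radius $2r-d(y,z)$. By the Brunn--Minkowski inequality, $u=r-R$ is admissible. We conclude by \eqref{eq:major} with $F=(r-\cdot)_+^k$.
\end{proof}

A \emph{profile of order $m$} is a continuous, concave, nonincreasing function $G:[0,1]\to(0,\infty)$ such that $\tau^mG(\tau)$ is nondecreasing. Let $E_G$ be $\R^{m+1}\times\R$ with unit ball
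\[
B_G=\{(x,v):|x|_\infty\le1,\ |v|\le G(|x|_\infty)\}.
\]
We denote by $E_G[Y]$ the model $E_G\times Y$ in which the distance from zero is $\max\{\|(x,v)\|,\,|x|_\infty+|y|\}$.

\begin{lem}\label{l:profile}
If $Y$ is elementary, then $E_G[Y]$ is isodiametric, and
\[
V_{E_G[Y]}(r)=c\,r^{m+2}\int_Y\psi_G(|y|/r)\,d\mu(y),\qquad\psi_G(t)=\int_0^{(1-t)_+}\tau^mG(\tau)\,d\tau .
\]
\end{lem}

\begin{proof}
The formula follows from Fubini's theorem. Let $R(y)$ be the average of the half-widths of $A_y$ in the directions $x_1,\dots,x_{m+1}$. Then $u=r-R$ is admissible. Take the Minkowski average of the images of $(A_y-A_y)/2$ under the cyclic permutations of these directions. It lies in $rB_G\cap\{|x|_\infty\le R(y)\}$. By the Brunn--Minkowski inequality, $A_y$ has measure at most $c\,r^{m+2}\psi_G(u(y)/r)$. Since $\psi_G$ is convex, \eqref{eq:major} applies.
\end{proof}

Put $a=2/3$. Let $P[Y]=\R^2\times Y$ and $P_{M,\delta}=\R^2\times\Z\times Q_{M,\delta}$, where the distances from zero are, respectively,
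\[
\max\{|s_1|+a|y|,\ |s_2|+|y|\},\qquad\max\{|s_1|+a|j|,\ |s_2|+|j|,\ |s_1|+|q|\}.
\]

\begin{lem}\label{l:P}
The model $P[\T]$ is isodiametric. If $\delta\le a$, so is $P_{M,\delta}$, and
\begin{equation}\label{eq:VP}
\tfrac14V_{P_{M,\delta}}(r)=r\,\beta(r)+\sum_{j\ne0}(r-a|j|)(r-|j|)_+,\qquad\beta(r)=\int(r-|q|)_+\,dq .
\end{equation}
\end{lem}

\begin{proof}
Let $R_1$ and $R_2$ be the half-widths of the planar fibers of $A$. For $P[\T]$, the functions $u_1=(r-R_1)/a$ and $u_2=r-R_2$ are admissible. Cutting the rectangle $[u_1,r/a]\times[u_2,r]$ along the diagonal of the plane, we get
\[
(r-au_1)_+(r-u_2)_+\le\int_{u_1}^\infty a(r-x)_+\,dx+\int_{u_2}^\infty(r-ax)\mathbf 1_{\{x<r\}}\,dx,
\]
with equality when $u_1=u_2$. It remains to apply \eqref{eq:major} to both terms.

For $P_{M,\delta}$, formula \eqref{eq:VP} is immediate. Helly's theorem on the line gives $t,t'\in\R$ such that $R_1(j,q)\le r-a|j-t|$ and $R_2(j,q)\le r-|j-t'|$ on nonempty fibers. By \eqref{eq:major}, the integral of $R_1(j,\cdot)$ over these fibers is at most $\beta(r)$. Hence
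\[
\tfrac14\mu(A)\le\sum_j\min\{\beta(r),(r-a|j-t|)_+\}\,(r-|j-t'|)_+ .
\]
This is convex in $t'$ between consecutive integers, so we may assume $t'=0$ and $t\ge0$. With $w_j=(r-|j|)_+$, the sum is at most
\[
\Xi(t)=r\min\{\beta(r),(r-at)_+\}+\sum_{j\ne0}w_j\,(r-a|j-t|)_+ .
\]
Since $\Xi(0)$ is the right-hand side of \eqref{eq:VP}, it suffices to show that $\Xi$ is nonincreasing.

If $t\le1/2$ and $1\le j<r$, then $r-a(j+t)\ge0$, so the terms $j$ and $-j$ have constant sum. If $t\ge1/2$, then $(r-at)_+\le(r-\delta/2)_+\le\beta(r)$. For almost every such $t$ it follows that
\[
\Xi'(t)/a\le\sum_{t<j<r}w_j-\sum_{t-r/a<j<t}w_j .
\]
The map $j\mapsto2\lfloor t\rfloor+1-j$ sends the first range into the second and does not increase $|j|$. Thus $\Xi'(t)\le0$.
\end{proof}

Now let $W$ be a model without lattices. We write its points as $(x,q)$, with $x\in W_\infty$ and $q$ in the compact part. For small $\lambda>0$, let $S_K(W)$ be the model $\R^K\times\Z^3\times\lambda W$ in which the distance from zero is
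\[
|s|_1+\max\{|j|+\|x\|,\ |(x,q)|\}.
\]
The variable $q$ affects the distance only when $j=0$. We have
\begin{equation}\label{eq:types}
S_K(W)_\infty=\ell_1^{K+3}\oplus_1W_\infty,\qquad S_K(W)_0=\ell_1^K\oplus_1W_0 .
\end{equation}

\begin{prop}\label{p:screen}
Let $W$ be an isodiametric model with no lattices and $b$ circles, and let $K\ge b+2$. Then $S_K(W)$ is isodiametric for all $\lambda\le\lambda_0$, where $\lambda_0>0$ depends only on $K$, on $\dim W_\infty$ and on the compact part of $W$.
\end{prop}

\begin{proof}
Put $e=\dim W_\infty$, $k=K+e$, $\widehat W=\ell_1^K\oplus_1\lambda W$ and $F=(r-\cdot)_+^k$. Give measure one to the unit balls of $W_\infty$ and $\widehat W_\infty$. Let $\delta$ be the diameter of the compact part of $\lambda W$. We assume $\lambda,\delta\le1$, and all constants below are independent of $\lambda$. The balls of $S_K(W)$ have measure
\begin{equation}\label{eq:VS}
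V(r)=V_{\widehat W}(r)+\sum_{j\ne0}F(|j|)\ge\sum_{j}F(|j|)-k\delta r^{k-1}.
\end{equation}

Let $\diam A\le2r$. If $r<1/2$, then $j$ is constant on $A$ and Lemma~\ref{l:sums} applies. So assume $r\ge1/2$. By the proof of that lemma, we may suppose that $A=\{|s|_1+v\le r\}$, with $v$ admissible and $1$-Lipschitz on $\Z^3\times\lambda W$. Let $A_j\subset\widehat W$ be the fiber over $j$. Define $u(j)\in[0,r]$ so that the projection of $A_j$ to $\widehat W_\infty$ has measure $F(u(j))$, with $u(j)=\infty$ if $A_j$ is empty. Then $\mu(A_j)\le F(u(j))$, and $u$ is admissible by the Brunn--Minkowski inequality. After a translation, $\tau=u(0)=\min u$.

\smallskip
\textbf{Claim 1.} If $\tau\le1/4$, then $\mu(A_0)\le V_{\widehat W}(r)-c\,\tau^{k-1}$.

Let $v_0=\min v(0,\cdot)$. Since $v$ is $1$-Lipschitz, $A_0$ contains a ball of radius $r-v_0$. Hence $\tau\le v_0$. The set $\{v(0,\cdot)\le\varrho\}$ is therefore empty for $\varrho<\tau$, and it always has measure at most $V_{\lambda W}(\varrho)$. Comparing with \eqref{eq:integral},
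\[
\mu(A_0)\le V_{\widehat W}(r)-c\int_0^\tau(r-\varrho)^{K-1}V_{\lambda W}(\varrho)\,d\varrho .
\]
The claim follows, since $V_{\lambda W}(\varrho)\ge c\varrho^{e+b}$ for $\varrho\le1$ and $e+b+1\le k-1$.

\smallskip
\textbf{Claim 2.} If $\tau$ is small in terms of $k$, then
\[
\sum_{j\ne0}\big(F(u(j))-F(|j|)\big)\le C\tau^k .
\]

Put $f=-F'$. Since $u(j)\ge|j|-\tau$, the left-hand side is at most
\begin{equation}\label{eq:layers}
\int_0^\tau\Big(\sum_{j\in D_s}f(|j|-s)-\sum_{j\in U_s}f(|j|+s)\Big)ds,
\end{equation}
where $D_s=\{j\ne0:u(j)<|j|-s\}$ and $U_s=\{j\ne0:u(j)>|j|+s\}$. Fix $s$ with $D_s\ne\emptyset$. By a \emph{cone of dimension $p$} we mean the set of points of $\Z^3$ with a given sign vector having $p\ge1$ nonzero entries. It has $\binom{l-1}{p-1}$ points on the sphere $\{|j|=l\}$, and this sphere has $4l^2+2\le6l^2$ points.

Let $D$ be the union of the cones that meet $D_s$. Let $D'\supset D$ be the set of nonzero points in the closed octants that meet $D$. By admissibility, $-D'\subset U_s$, and no two points of $D$ are opposite. In particular, $D$ contains at most one half-axis, so $D'\setminus D$ contains two half-axes. It also contains a cone of dimension at least two. Otherwise, passing from an octant to the adjacent ones, we would find all open octants in $D$. Thus $D'\setminus D$ has at least $l$ points on the sphere of radius $l$.

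Only $l<r$ matters in the second sum of \eqref{eq:layers}. The integrand is therefore at most the sum, over the cones of $D$, of
\begin{equation}\label{eq:H}
k\Big(H_p(r+s)-\big(1+\tfrac1{6r}\big)H_p(r-s)\Big),\qquad H_p(\varrho)=\sum_{l\ge p}\tbinom{l-1}{p-1}(\varrho-l)_+^{k-1}.
\end{equation}
For $x>0$, the quantities $H_p(p+x)$ and $xH_p'(p+x)$ are both comparable to $x^{k-1}(1+x)^p$. Take $x=r-s-p$, so that $r\le x+4$, and fix a large constant $L$. If $x\ge Ls$ and $s$ is small, then
\[
\log\frac{H_p(r+s)}{H_p(r-s)}\le\frac{Cs}x\le\frac{C(s+4/L)}r\le\log\Big(1+\frac1{6r}\Big),
\]
so \eqref{eq:H} is nonpositive. If $x<Ls$, then \eqref{eq:H} is at most $Cs^{k-1}$. This proves Claim~2.

\smallskip
The two claims give $\tau_0>0$ such that $\mu(A)\le V(r)$ whenever $\tau\le\tau_0$. If $\tau>\tau_0$, we integrate \eqref{eq:stable} against $F''(\varrho)\,d\varrho$ and obtain
\[
\mu(A)\le\sum_jF(u(j))\le\sum_jF(|j|)-c\,r^{k-1}.
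\]
By \eqref{eq:VS}, this is at most $V(r)$ when $\lambda$ is small.
\end{proof}

From now on, the parameter $\lambda$ in $S_K(W)$ is small enough for the proposition to apply.

\begin{lem}\label{l:close}
Let $W$ and $Y$ be isodiametric models, where $W$ has one circle and no lattices. Assume that $Y_\infty=W_0$ and $Y_0=W_\infty\ne\{0\}$. For $K\ge11$ put
\begin{equation}\label{eq:triple}
X^1=S_K(W),\qquad X^2=\ell_1^K\oplus_1Y,\qquad X^3=S_{K-3}(W_\infty\oplus_1\T^6).
\end{equation}
Then $\lambda_1X^1\oplus_\infty\lambda_2X^2\oplus_\infty\lambda_3X^3$ is closed and isodiametric for all $\lambda_1,\lambda_2,\lambda_3>0$.
\end{lem}

\begin{proof}
The three models are isodiametric by Lemma~\ref{l:sums} and Proposition~\ref{p:screen}. By \eqref{eq:types}, we have $X^1_0=X^2_\infty$, $X^2_0=X^3_\infty$ and $X^3_0=X^1_\infty$, up to the order of the coordinates.
\end{proof}

\section{A closed model with exact volume growth}

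In this section we prove Theorem~\ref{t:model}, by finding closed isodiametric models whose defects add up to zero.

\subsection{Regular models}

We call $X$ \emph{regular} if $\phi_X\in C^{20}([0,\infty))$ and $\phi_X'(0)=\phi_X'''(0)=0$. We denote by $a_l(\phi)$ the coefficient of $t^l$ in the Taylor expansion of $\phi$ at zero. Let $\cF$ be the set of defects of closed, regular, isodiametric models. It is stable under sums and under $\phi\mapsto\phi(\lambda\,\cdot)$.

Let $B_l$ be the $1$-periodic Bernoulli functions. For a compactly supported $h\in C^{42}([0,\infty))$ put
\[
Th(t)=t\Big(\frac{h(0)}2+\sum_{l\ge1}h(lt)\Big).
\]
By the Euler--Maclaurin formula, $Th$ is an even polynomial $\int h-h'(0)t^2/12+\cdots$ plus a multiple of $t^{42}\int B_{42}(x/t)h^{(42)}(x)\,dx$. Hence $Th\in C^{20}([0,\infty))$, and its odd Taylor coefficients vanish.

In the notation of Proposition~\ref{p:screen}, put $h_0(x)=(1-x)_+^k$ and $h_1(x)=x^2h_0(x)$. The equality in \eqref{eq:VS} becomes
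\begin{equation}\label{eq:regS}
t^{k+3}V(1/t)=4\,Th_1(t)+2t^2\,Th_0(t)+t^3\big(e^{\phi_{\widehat W}(t)}-1\big).
\end{equation}
So $S_K(W)$ is regular, with $a_2>0$, whenever $k\ge43$ and $e^{\phi_{\widehat W}}\in C^{20}([0,\infty))$. If $W=E\oplus_1\T^m$ with $E$ a normed space, the second condition follows from the first, because then $e^{\phi_{\widehat W}(t)}=\int(1-t|q|)_+^k\,dq$.

Our first closed models come from
\[
X^\downarrow=\ell_1^{53}\oplus_1\Z,\qquad X^\uparrow=S_{49}(\R\oplus_1\T^4).
\]
Both are isodiametric and regular, with $a_2>0$. Moreover $X^\downarrow_\infty=X^\uparrow_0=\ell_1^{54}$ and $X^\downarrow_0=X^\uparrow_\infty=\ell_1^{53}$. Therefore
\[
\theta_{\lambda,\lambda'}=\phi_{\lambda X^\downarrow}+\phi_{\lambda'X^\uparrow}\in\cF,
\]
and for some $\alpha,\alpha'>0$ we have
\begin{equation}\label{eq:tune}
a_2(\theta_{\lambda,\lambda'})=\alpha\lambda^2+\alpha'\lambda'^2,\qquad\theta_{\lambda,\lambda'}(\infty)=\log(\lambda/\lambda')+\theta_{1,1}(\infty).
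\end{equation}

\begin{lem}\label{l:pm}
There are $\phi_+,\phi_-\in\cF$ such that $\phi_+\ge\phi_+(\infty)$, $\phi_-\le\phi_-(\infty)$ and $\phi_+(\infty)<0<\phi_-(\infty)$.
\end{lem}

\begin{proof}
For small $r$ we have $V_X(r)=c_0r^{\dim X_0}$. Put $\Psi_X(r)=\log(V_X(r)/c_0r^{\dim X_0})$ for all $r$. Clearly $\Psi_{X^\downarrow}\ge0$. For $r\le1$, a ball of $X^\uparrow$ is, up to a null set, a quotient of a ball of $\ell_1^{54}$, so $\Psi_{X^\uparrow}(r)\le0$. The same holds for $r\ge1$ if the torus in $X^\uparrow$ is small enough. Indeed, $V_{X^\uparrow}(r)\le Cr^{53}$ in this range, while $c_0\to\infty$ as the torus shrinks.

Furthermore, $\Psi_{X^\downarrow}(r)=\log^+r+O(1)$ and $\Psi_{X^\uparrow}(r)=-\log^+r+O(1)$, and both vanish for small $r$. It follows that
\[
\theta_{\lambda,\lambda'}(1/r)-\theta_{\lambda,\lambda'}(\infty)=\Psi_{X^\downarrow}(r/\lambda)+\Psi_{X^\uparrow}(r/\lambda')
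\]
is nonnegative if $\lambda/\lambda'$ is small and nonpositive if $\lambda/\lambda'$ is large. The signs at infinity follow from \eqref{eq:tune}.
\end{proof}

\subsection{Signs of Mellin transforms}

Put $\cD=t\,d/dt$ and
\[
\Pi(z)=z(z-2)(z-4)(z-5)(z-6).
\]
If $\phi$ is the defect of a regular model, then $\Pi(\cD)\phi$ is $O(t^7)$ at zero and eventually constant. It is eventually zero when the model is closed. We may thus define
\[
\Lambda_\gamma(\phi)=\int_0^\infty\Pi(\cD)\phi(t)\,t^{-\gamma-1}\,dt
\]
for $0<\gamma\le6$, and also for $\gamma=0$ when $\phi\in\cF$. We have $\Lambda_\gamma(\phi(\lambda\,\cdot))=\lambda^\gamma\Lambda_\gamma(\phi)$. Integration by parts gives
\begin{equation}\label{eq:Lambda}
\Lambda_\gamma(\phi)=
\begin{cases}
\Pi'(0)\,\phi(\infty)&\text{if }\gamma=0,\\
-\Pi'(\gamma)\,a_\gamma(\phi)&\text{if }\gamma\in\{2,4,5,6\},\\
\Pi(\gamma)\int_0^\infty\phi(t)\,t^{-\gamma-1}dt&\text{if }\gamma>0\text{ and }\phi(t)=O(t^7).
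\end{cases}
\end{equation}

\begin{lem}\label{l:signs}
For every $\gamma\in[0,6]$, the functional $\Lambda_\gamma$ takes both positive and negative values on $\cF$.
\end{lem}

\begin{proof}
For $\gamma=0$ we use Lemma~\ref{l:pm}. For $\gamma>0$ we apply Lemma~\ref{l:close} with
\[
W=P[\T]\oplus_\infty\ell_\infty^N,\qquad Y=P_{M,\delta}\oplus_\infty\ell_\infty^N,\qquad0\le N\le3,\quad K\ge50,\quad\delta\le\tfrac23.
\]
The function $V_W$ is continuous, and it is a polynomial for large $r$. By \eqref{eq:integral} and \eqref{eq:regS}, the models $X^1$ and $X^3$ are regular. Their contribution to $\Lambda_\gamma$ tends to zero as $\lambda_1,\lambda_3\to0$. So it suffices to show that $X^2$ is regular and that $\Lambda_\gamma(\phi)$ takes both signs for $\phi=\phi_{X^2}$, as the parameters vary.

We have
\[
\sum_{j\in\Z}(r-|j|)_+=r^2+\tfrac16-B_2(r),\qquad\sum_{j\in\Z}(r-|j|)_+^2=\tfrac23r^3+\tfrac r3-\tfrac23B_3(r).
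\]
Substituting in \eqref{eq:VP}, we get $\frac14V_{P_{M,\delta}}(r)=\frac79r^3+\kappa r+\sigma(r)$, where
\[
\kappa=\frac5{18}-\frac\delta2,\qquad\sigma(r)=r\int(|q|-r)_+\,dq-\frac r3B_2(r)-\frac49B_3(r).
\]
The functions $L_N(t)=\int_0^\infty r^N\sigma(r)e^{-tr}dr$ extend analytically to $t=0$, since the $B_l$ have mean zero. For large $r$, the $K$-fold integral of $r^N\sigma(r)$ is a polynomial plus a combination of terms $r^iB_l(r)$ with $i\le N+1$ and $l\ge K+2$. The Laplace transform of this polynomial is the principal part of $t^{-K}L_N(t)$ at zero. By \eqref{eq:integral}, it follows that $X^2$ is regular and
\begin{equation}\label{eq:expansion}
e^{\phi(t)}=1+c_1\kappa t^2+c_2L_N(0)t^{N+4}-c_3L_{N+1}(0)t^{N+5}+O(t^{N+6}),
\end{equation}
with $c_1,c_2,c_3>0$.

\smallskip
\textbf{Claim.} If $M=1$ and $\delta=5/9$, so that $\kappa=0$, then $L_3(t)>0$ for all $t>0$.

By \eqref{eq:VP}, $\sigma(r)\ge\frac12r^2-\frac79r^3$. Hence $L_3(t)\ge60t^{-6}-560t^{-7}>0$ for $t\ge10$. Let $t\le10$ and $z_l=t-2\pi il$. The Fourier series of $B_2$ and $B_3$ give
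\[
L_3(t)=\frac12\int_0^\delta r^4(\delta-r)e^{-tr}dr-\sum_{l\ge1}\Big(\frac{8\operatorname{Re}z_l^{-5}}{\pi^2l^2}+\frac{4\operatorname{Im}z_l^{-4}}{\pi^3l^3}\Big).
\]
Each of the two fractions is at most $4\pi^{-3}l^{-3}|z_l|^{-4}$. The argument of $z_1^{-1}$ lies in $[\pi/6,\pi/2]$. For $l=1$, the first fraction is negative when this argument is at most $\pi/4$, and the second is nonpositive otherwise. Also $|z_1/z_l|^4\le0.3$ for $l\ge2$, and $\sum_{l\ge2}l^{-3}\le0.21$. So the series is at most $0.15\,|z_1|^{-4}$.

By Jensen's inequality, the first term of $L_3(t)$ is at least
\[
\frac{\delta^6}{60}\,e^{-5\delta t/7}\ge4.9\cdot10^{-4}\,e^{-0.4t}.
\]
The function $e^{-0.4t}|z_1|^4$ is decreasing and exceeds $350$ at $t=10$. Since $4.9\cdot10^{-4}\cdot350>0.17$, the claim is proved.

\smallskip
For these values of $M$ and $\delta$, integrating in $t$ gives $L_1(0)>0$ and $L_0(0)>0$. By \eqref{eq:expansion}, the choice $N=0$ gives $a_4>0$ and $a_5<0$, while $N=1$ gives $a_5>0$. If instead $N=3$ and $\delta\in\{1/3,2/3\}$, then $\phi=\log(1+c_1\kappa t^2)+O(t^7)$, where $\kappa$ takes both signs. This gives $a_4<0$, and both signs for $a_2$ and $a_6$. By \eqref{eq:Lambda}, the lemma holds for $\gamma\in\{2,4,5,6\}$.

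For the remaining $\gamma$ we take $N=3$ and $\delta=5/9$, so that $\phi=O(t^7)$. We must show that $J=\int_0^\infty\phi(t)t^{-\gamma-1}dt$ takes both signs. With $\chi_K(x)=(1-x/K)_+^{K-1}$, formula \eqref{eq:integral} reads
\[
e^{\phi(t/K)}=1+b_Kt^7\int_0^\infty\chi_K(tr)\,r^3\sigma(r)\,dr,\qquad\lim_{K\to\infty}b_K=\frac1{560}.
\]
The integral is bounded for $t\le1$, uniformly in $K$ and $M$. To see this, integrate the oscillating terms by parts five times and use $|\chi_K^{(l)}(x)|\le e^{-x/2}$ for $l\le5$.

Let $M=1$ and $K\to\infty$. Since $V_{P_{1,\delta}}(r)\ge cr^3$, we have $\phi(t/K)\ge-C\min\{t^7,1\}$. Moreover $\phi(t/K)\to\log(1+t^7L_3(t)/560)>0$. By Fatou's lemma, $J>0$ for large $K$.

Now let $K=50$ and $M\to\infty$. Uniformly in $M$, we have $\phi(t)\le C\min\{t^7,1+|\log t|\}$. By the law of large numbers, $\beta(r)\to0$ for $r<\delta/2$. Hence $\phi(t)\to-\infty$ for $t>2/\delta$, and $J\to-\infty$.
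\end{proof}

\subsection{Approximate cancellation}

Let $\cE$ be the Banach space of functions $\phi$ on $[0,\infty)$ that are constant on $[1,\infty)$ and satisfy $\cD^l\phi\in C^6([0,\infty))$ for $0\le l\le11$. Its norm is
\[
\|\phi\|=\max_{0\le l\le11}\|\cD^l\phi\|_{C^6}.
\]
For $\phi\in\cF\cap\cE$, the map $\lambda\mapsto\phi(\lambda\,\cdot)$ is continuous from $[1,\infty)$ to $\cE$, and $\|\phi(\lambda\,\cdot)\|\le\lambda^6\|\phi\|$. The next argument is in the spirit of Landau's theorem on Laplace transforms of nonnegative functions.

\begin{prop}\label{p:cone}
For every $\phi_0\in\cF\cap\cE$ and $\ep>0$ there are $\phi\in\cF\cap\cE$ and an integer $\nu\ge1$ such that $\|\phi_0+\phi/\nu\|<\ep$.
\end{prop}

\begin{proof}
The closure of the set of all such $\phi/\nu$ is a convex cone. If the statement fails, the Hahn--Banach theorem gives $\ell\in\cE^*$ with $\ell\ge0$ on $\cF\cap\cE$ and $\ell(\phi_0)>0$.

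By Lemma~\ref{l:signs} and compactness, there is a finite family $(\phi_i)$ in $\cF$ on which every $\Lambda_\gamma$, $0\le\gamma\le6$, takes both signs. After dilations it lies in $\cE$. We add to it $\phi_0$, and also $\phi_+$ and $\phi_-$, dilated so that $[1,\infty)$ is the largest half-line on which each is constant. For $x\ge0$ and $y\in\R$ put
\[
h_i(x)=\ell(\phi_i(e^x\,\cdot)),\qquad g_i(y)=(\Pi(\cD)\phi_i)(e^{-y}).
\]
Then $h_i$ is continuous, with $0\le h_i(x)\le Ce^{6x}$. The function $g_i$ vanishes for $y\le0$, and $|g_i(y)|\le Ce^{-7y}$.

The multiplicative convolution $\int_0^\infty\phi_i(t/s)\phi_j(s)\,ds/s$ converges absolutely and is symmetric in $i,j$. The operator $\Pi(\cD)$ can be applied to either factor. Thus $\int\phi_i(e^{x+y}\,\cdot)g_j(y)\,dy$, which converges in $\cE$, is also symmetric in $i,j$. Applying $\ell$, we get
\begin{equation}\label{eq:conv}
\int_0^\infty h_i(x+y)g_j(y)\,dy=\int_0^\infty h_j(x+y)g_i(y)\,dy\qquad\text{for }x\ge0 .
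\end{equation}

\smallskip
\textbf{Claim.} The function $H=\sum_ih_i$ is integrable.

Otherwise, the abscissa of convergence $\gamma$ of its Laplace transform lies in $[0,6]$. For $0<\eta<1/2$ and $R>0$ put $w(x)=e^{-\gamma x-\eta|x-R|}$. The integral $I=\int_0^\infty Hw$ is finite. As $R\to\infty$ we have $e^{\eta R}I\to\infty$, so the probability measure $Hw\,dx/I$ gives vanishing mass to bounded sets. Since $\int g_j(y)e^{\gamma y}dy=\Lambda_\gamma(\phi_j)$,
\[
\int_0^xw(x-y)g_j(y)\,dy=w(x)\big(\Lambda_\gamma(\phi_j)+O(\eta+e^{-x})\big).
\]
Integrate \eqref{eq:conv} against $w/I$, and let first $R\to\infty$ and then $\eta\to0$, along subsequences. The numbers $I^{-1}\int h_iw$ converge to some $p_i\ge0$, with sum one, such that
\[
p_i\Lambda_\gamma(\phi_j)=p_j\Lambda_\gamma(\phi_i)\qquad\text{for all }i,j.
\]
So the vector $(\Lambda_\gamma(\phi_j))_j$ is a multiple of $(p_j)_j$. This contradicts the choice of the family and proves the claim.

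\smallskip
Put $\Phi_i(y)=\phi_i(e^{-y})-\phi_i(\infty)$. This function vanishes for $y\le0$, and it is bounded along with its first five derivatives. By \eqref{eq:conv}, the function
\[
\Delta_{ij}(x)=\int_0^\infty\big(h_i(z)\Phi_j(z-x)-h_j(z)\Phi_i(z-x)\big)dz
\]
solves $\Pi(d/dx)\Delta_{ij}=0$ for $x\ge0$. It tends to zero at infinity and the roots of $\Pi$ are nonnegative, so $\Delta_{ij}=0$ for $x\ge0$. Now $\Phi_+\ge0\ge\Phi_-$, and both functions are nonzero at points arbitrarily close to $0$. Hence $\Delta_{+-}=0$ forces $h_+=h_-=0$, and then $\Delta_{0+}=0$ forces $h_0=0$. This contradicts $h_0(0)=\ell(\phi_0)>0$.
\end{proof}

\subsection{Exact cancellation}

\begin{prop}\label{p:flex}
There are $\phi_*\in\cF\cap\cE$ and $\ep_*>0$ with the following property. Let $g\in C^{20}([0,\infty))$ vanish on $[1,\infty)$, with $g(t)=O(t^4)$ at zero and $\|g\|<\ep_*$. Then $\phi_*-g$ is the defect of a closed isodiametric model having a digit.
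\end{prop}

\begin{proof}
Let $p(\tau)=\tau^{102}(3-\tau-\tau^2)$, so that $p(1)=1$. The polynomials $p'/\tau^{101}$ and $G_2=p''/\tau^{100}$ satisfy
\begin{equation}\label{eq:open}
G>0,\qquad G'<0,\qquad G''<0,\qquad mG+\tau G'>0\qquad\text{on }[0,1],
\end{equation}
with $m=101$ and $m=100$, respectively. These conditions are open in $C^2([0,1])$, and they imply that $G$ is a profile of order $m$. Fix a smooth $\chi$ that equals one on $[0,1]$ and zero on $[2,\infty)$. Put
\[
p_1(\tau)=p(\tau)+\chi(\tau/\eta)\frac{p(\tau)^2}{1-p(\tau)},\qquad G_1=p_1'/\tau^{101}.
\]
We fix $\eta>0$ so small that $G_1$ satisfies \eqref{eq:open} and $p_1(1)=1$. We apply Lemma~\ref{l:close} with $K=11$ and
\[
W=E_{G_1}[Q_{1,1}]\oplus_\infty E_{G_2}[\T],\qquad Y=E_{G_1}\oplus_\infty E_{G_2}[\Z].
\]
Lemma~\ref{l:profile} gives $e^{\phi_Y}=c\,T\psi_{G_2}$ and
\begin{equation}\label{eq:W}
e^{\phi_W(t)}=c\,(1+\psi_{G_1}(t))\,\omega(t),\qquad\omega(t)=\frac{1-p((1-t)_+)}t>0 .
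\end{equation}
Both functions have bounded continuous derivatives of orders $1$ to $20$. By \eqref{eq:integral}, passing from a model $Z$ to $\ell_1^{11}\oplus_1Z$ replaces $e^{\phi_Z(t)}$ by
\[
c\int_0^1(1-s)^{10}s^{\dim Z_\infty}e^{\phi_Z(t/s)}\,ds.
\]
Here $\dim Z_\infty>200$, so we may differentiate $20$ times under the integral. Together with \eqref{eq:regS}, this shows that the three models \eqref{eq:triple} are regular.

For $t\ge1-\eta$ we have $(1+\psi_{G_1}(t))\,\omega(t)=1/t$. Let $\lambda$ be the small parameter in $X^1=S_{11}(W)$, and put $r_0=\lambda/(1-\eta)<1$. Then $V_{X^1}$ is a multiple of a power of $r$ on $(0,r_0]$. Choose $\lambda_2,\lambda_3$ so large that the same holds for $\lambda_2X^2$ and $\lambda_3X^3$. The defect $\phi_*$ of
\[
r_0^{-1}\big(X^1\oplus_\infty\lambda_2X^2\oplus_\infty\lambda_3X^3\big)
\]
then belongs to $\cF\cap\cE$.

We now replace $G_1$ by
\[
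\widetilde G_1(\tau)=G_1(\tau)-\tau^{-101}\zeta'(1-\tau),
\]
where $\zeta$ is small in $C^3$, vanishes on $[1-\eta,\infty)$ and satisfies $\zeta(0)=0$. This is still a profile, and $\psi_{\widetilde G_1}=\psi_{G_1}+\zeta$. The volume of the unit ball of $E_{G_1}$, the threshold in Proposition~\ref{p:screen} and the defects of $X^2$ and $X^3$ are all unchanged. Let $k=11+\dim W_\infty$. By \eqref{eq:integral}, \eqref{eq:VS} and \eqref{eq:W}, the change in $V_{X^1}$ is the $11$-fold integral of
\begin{equation}\label{eq:change}
c\,r^{k-11}\,\zeta(\lambda/r)\,\omega(\lambda/r).
\end{equation}
We want this change to equal $(e^{-g(r_0/r)}-1)V_{X^1}(r)=r^kh(1/r)$, where
\[
h(t)=c_{X^1}\,e^{\phi_{X^1}(t)}\,t^{-3}\big(e^{-g(r_0t)}-1\big).
\]
Since $g(t)=O(t^4)$, the functions $\cD^lh$, for $l\le11$, vanish at zero and have $C^3$ norm at most $C\|g\|$. They also vanish on $[1/r_0,\infty)$. Finally,
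\[
\frac{d^{11}}{dr^{11}}\big(r^kh(1/r)\big)=r^{k-11}\,\widetilde h(1/r),\qquad\widetilde h=(k-\cD)(k-1-\cD)\cdots(k-10-\cD)h .
\]
So we take $\zeta(t)=\widetilde h(t/\lambda)/(c\,\omega(t))$, with $c$ as in \eqref{eq:change}. It has all the required properties when $\|g\|$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:model}]
Fix $\lambda_*$ so large that $\theta_{\lambda,\lambda'}\in\cE$ for all $(\lambda,\lambda')$ near $(\lambda_*,\lambda_*)$. By Proposition~\ref{p:cone}, there are $\phi\in\cF\cap\cE$ and $\nu\ge1$ such that
\[
g=\phi_*+\theta_{\lambda,\lambda'}+\phi/\nu
\]
has arbitrarily small norm when $\lambda=\lambda'=\lambda_*$. The two functions in \eqref{eq:tune} define a local diffeomorphism of the variables $(\lambda,\lambda')$. Hence a small change of these variables gives $a_2(g)=g(\infty)=0$, while keeping $\|g\|<\ep_*$. Then $g(t)=O(t^4)$, and Proposition~\ref{p:flex} applies.

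Take $\nu$ copies of the model with defect $\phi_*-g$, $\nu$ copies of the model with defect $\theta_{\lambda,\lambda'}$, and one copy of the model with defect $\phi$. Their $\oplus_\infty$ sum is closed and isodiametric, it has a digit, and its defect is zero.
\end{proof}

\section{Upper blow-up and proof of the main theorem}

Let $X=\prod_{i\in I}X_i$ be the model of Theorem~\ref{t:model}, with norm $\cN$. The model $X\oplus_\infty\R$ has the same properties, so $n$ may be any sufficiently large integer. Let $\pi$ be a bijection from the line and circle indices to the line and lattice indices that induces an isometry from $X_0$ to $X_\infty$. Put $\ep_h=2^{-h^2}$.

\subsection{A compact group}

For $h\ge1$ and $i\in I$ we call $(h,i)$ a \emph{slot} of \emph{generation} $h$, of the same type as $X_i$. We identify $(h,i)$ with $(h+1,\pi(i))$ whenever $\pi(i)$ is defined. The equivalence classes $[h,i]$ are called \emph{variables}. If $i$ is periodic under $\pi$, the class is infinite and consists of line slots. A digit slot forms a class by itself. Every other class has at most $\#I$ slots, begins at a circle slot or in generation one, and ends at a lattice slot.

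To each variable $v$ we attach a closed subgroup $\Gamma_v$ of a circle. For a digit slot $(h,i)$ we take $\ep_hX_i$. Otherwise we start from the circle $\ep_hX_i$ if $v$ begins at a circle slot $(h,i)$, and from a circle of length one in the remaining cases. If $v$ is infinite, $\Gamma_v$ is this circle. If $v$ ends at the lattice slot $(h',j)$ and the circle has length $l$, then $\Gamma_v$ is its subgroup of order $\lceil l/(\lambda_j\ep_{h'})\rceil$.

Let $\Gamma=\prod_v\Gamma_v$, with Haar measure $\mu$, and put
\[
d_h(x,y)=\cN\big((|x_{[h,i]}-y_{[h,i]}|)_{i\in I}\big),\qquad d=\sup_hd_h .
\]
By the choice of $\pi$, the line and circle slots of generation $h$ have the same norm as the line and lattice slots of generation $h+1$. Therefore $d_{h+1}\le d_h+C\ep_{h+1}$. In particular, $d$ is an invariant distance inducing the product topology. For the same reason, $d_h(x,y)\le d_{h+1}(x,y)$ if $x$ and $y$ agree in the lattice and digit slots of generation $h$.

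We write $x\sim_hy$ if $x$ and $y$ agree in all lattice and digit slots of generations smaller than $h$. The previous remarks give
\begin{equation}\label{eq:dh}
d_h(x,y)\le d(x,y)\le d_h(x,y)+C\ep_{h+1}\qquad\text{if }x\sim_hy .
\end{equation}
Moreover, there is $c_0>0$ such that $d(x,y)<c_0\ep_{h-1}$ implies $x\sim_hy$.

\begin{teo}[Upper blow-up]\label{t:blowup}
A positive multiple of $\mu$ satisfies \eqref{eq:federer} on $(\Gamma,d)$.
\end{teo}

\begin{proof}
Let $h$ be large and $\Gamma^h=\prod_{i\in I}\Gamma_{[h,i]}$. In a line or lattice slot, the group $\Gamma_{[h,i]}$ lies in a circle of length at least $c\ep_{h-1}$. In a line or circle slot it is $C\ep_{h+1}$-dense in its circle. In a lattice slot its mesh is that of $\ep_hX_i$, up to a factor $1+O(4^{-h})$.

We define $\varpi:\ep_hX\to\Gamma^h$ coordinatewise. On a digit it is the identity. On a lattice it is the homomorphism that sends the generator to a shortest nonzero element. On a line or circle it is the natural map onto the circle, followed by rounding to the nearest point of $\Gamma_{[h,i]}$.

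Fix a small $c_1\in(0,c_0/2)$, and let $B$ be the ball of radius $3c_1\ep_{h-1}$ about zero in $\ep_hX$. On $B$ no line or lattice wraps around its circle. So for $x,y\in B$ we have
\[
d_h(\varpi x,\varpi y)=(1+O(4^{-h}))\,|x-y|+O(\ep_{h+1}).
\]
Furthermore, let $A'\subset\Gamma^h$ be a Borel set within distance $2c_1\ep_{h-1}$ of zero. Its Haar measure is the measure of $B\cap\varpi^{-1}(A')$, multiplied by a constant that depends only on $h$.

Let $c_1\ep_h\le r\le c_1\ep_{h-1}$, and let $A\subset\Gamma$ be compact, with $0\in A$ and $\diam A\le2r$. Then $A\subset\{x\sim_h0\}$, and this condition involves no variable of generation $h$. If $A'$ is the projection of $A$ to $\Gamma^h$, then $B\cap\varpi^{-1}(A')$ has diameter at most $2r(1+C4^{-h})$. Since $X$ is isodiametric and $V_X(r)=cr^n$, there is $\omega_h>0$ such that
\[
\mu(A)\le(1+C4^{-h})\,\omega_hr^n .
\]
By \eqref{eq:dh}, the ball $\B(0,r)$ contains every $x\sim_h0$ with $d_h(x,0)\le r-C\ep_{h+1}$. With the same constant $\omega_h$, this gives
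\[
\mu(\B(0,r))\ge(1-C4^{-h})\,\omega_hr^n .
\]
At $r=c_1\ep_h$ the estimates for both $h$ and $h+1$ apply, so $\omega_{h+1}/\omega_h=1+O(4^{-h})$. Thus $\omega_h$ has a finite positive limit, and the theorem follows by translation invariance.
\end{proof}

\subsection{Embedding in a product of Heisenberg groups}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:circle}, there are isometric embeddings $\iota_v:\Gamma_v\to(\H^1)^4$ that send zero to the identity. Let $b=\#I$, and let $L\ge2b$ be a multiple of the lengths of all cycles of $\pi$. Let $\G$ be the product of copies of $(\H^1)^4$ indexed by $(l,i)\in(\Z/L\Z)\times I$, and put
\[
\rho(g,g')=\max_l\,\cN\big((d_*(g_{l,i},g'_{l,i}))_{i\in I}\big).
\]
Since $\cN$ is absolute, $\rho$ is a homogeneous distance. It is geodesic, as one sees by moving along constant speed geodesics in all factors at once.

We define $f:\Gamma\to\G$. If $i$ is periodic under $\pi$, the slots $(h,i)$ with $h\equiv l$ modulo $L$ belong to a single variable $v$, and we put $f_{l,i}(x)=\iota_v(x_v)$. Otherwise we put
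\[
f_{l,i}(x)=\prod_{h\equiv l}\iota_{[h,i]}(x_{[h,i]}),
\]
with $h$ increasing from left to right. For $h>b$, the factor of index $h$ is within distance $C\ep_{h-b+1}$ of the identity, so the product converges.

Let $h>b$ and $x\sim_hy$. The finite variables with a slot in a generation $h'\le h-b$ end before generation $h$. Their factors are equal for $x$ and $y$, and they cancel by left invariance. The factors with $h'>h-b+L$ change each distance by at most $C\ep_{h+1}$. The remaining $L$ generations include $h$ and meet each residue class once. By \eqref{eq:dh},
\[
\rho(f(x),f(y))=\max_{h-b<h'\le h-b+L}d_{h'}(x,y)+O(\ep_{h+1})=d(x,y)+O(\ep_{h+1}).
\]
Fix a large $h_0$, and consider the compact open subgroup $\Gamma'=\{x\sim_{h_0}0\}$. For distinct $x,y\in\Gamma'$, we apply the last estimate with the smallest $h\ge h_0$ such that $d(x,y)\ge c_0\ep_h$. It gives
\[
\rho(f(x),f(y))=(1+O(4^{-h}))\,d(x,y).
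\]
Hence $f$ is bi-Lipschitz on $\Gamma'$, and its distortion tends to one uniformly at small scales.

Put $\Sigma=f(\Gamma')$. By Theorem~\ref{t:blowup}, a multiple of the image of $\mu$ restricted to $\Gamma'$ satisfies \eqref{eq:federer} on $\Sigma$. Proposition~\ref{p:area} identifies this measure with $\cH^n$, $\cS^n$ and $\cC^n$. This proves that $0<\cH^n(\Sigma)<\infty$, together with assertions (1) and (2).

Suppose that (3) fails. Then there are a compact set $A\subset\R^n$ of positive measure and a bi-Lipschitz map $g:A\to\Gamma'$. Since $\mu$ is doubling, we may choose a density point $z\in A$ such that $g(z)$ is a density point of $g(A)$. Fix a digit index $i$, and let $y_h$ be obtained from $g(z)$ by changing the variable $[h,i]$. Then $d(y_h,g(z))=c_2\ep_h$ for a constant $c_2>0$, and any two points that differ in this variable are at distance at least $c_2\ep_h$.

By the density of $g(A)$, there are $z_h\in A$ with $d(g(z_h),y_h)=o(\ep_h)$. For large $h$, the points $g(z_h)$ and $g(z)$ therefore differ in the variable $[h,i]$, and $|z_h-z|\le C\ep_h$. By the density of $A$, we can join $z$ to $z_h$ by a chain of points of $A$ with steps $o(\ep_h)$. The variable $[h,i]$ is constant along the image of this chain, which is a contradiction.
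\end{proof}

\end{document}
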